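\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\Sclass{\mathscr S}
\def\Aut{\operatorname{Aut}}
\def\Homeo{\operatorname{Homeo}}
\def\Sym{\operatorname{Sym}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{Classification of the abstract quotients of compactly generated topologically simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a non-discrete, compactly generated, totally disconnected locally compact group which is topologically simple. We determine which groups occur as proper abstract quotients of such a $G$. They are exactly the abstract quotients of second countable prosoluble groups whose order involves finitely many primes. In particular, a finite group occurs if and only if it is soluble. The same class arises from dense normal subgroups of arbitrary closed vertex-transitive automorphism groups of connected locally finite graphs. We also prove that $G$ is abstractly simple if and only if it is perfect, and that this is always the case when $G$ has a BN-pair with $B$ compact and open, as complete Kac-Moody groups over finite fields do.
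\end{abstract}

\section{Introduction}

We abbreviate ``totally disconnected locally compact'' to t.d.l.c. Following \cite{CRW2}, let $\Sclass$ be the class of non-discrete compactly generated t.d.l.c.\ groups which are topologically simple. Every non-trivial normal subgroup of a group in $\Sclass$ is dense, but the definition does not force it to be the whole group.

The gap between topological and abstract simplicity has been studied closely for complete Kac-Moody groups over a finite field $k$. For indecomposable Cartan matrices and $|k|>3$, R\'emy \cite{Re} proved topological simplicity. Carbone, Ershov and Ritter \cite{CER} deduced abstract simplicity from Tits' theorem on BN-pairs when the positive unipotent subgroup is topologically finitely generated, and they verified this under conditions on the $2\times2$ submatrices. Marquis \cite{Ma} removed these restrictions. He used a theorem of Caprace, Reid and Willis \cite{CRW1}, by which a dense normal subgroup contains the closure of every contraction group.

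For the class $\Sclass$ as a whole, the problem arises in the decomposition theory of Caprace and Monod \cite{CM}. Whether a group in $\Sclass$ can have a proper dense normal subgroup is Question~1 of \cite{CRW2}. That paper excludes this when some open subgroup is a direct product of two infinite profinite groups, and when some compact open subgroup is finitely generated and has finite abelianization. Without compact generation, examples were given by Willis \cite{Wi}.

Our goal is to describe all the quotients that can occur. The answer applies to a much larger class than $\Sclass$. A t.d.l.c.\ group is \emph{expansive} if it has a compact open subgroup with trivial normal core. The compactly generated expansive groups are the closed vertex-transitive automorphism groups of connected locally finite graphs, and they include all groups in $\Sclass$. We call a profinite group \emph{admissible} if it is second countable and prosoluble, and its order involves only finitely many primes.

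\begin{theorem}\label{main}
For an abstract group $Q$, the following are equivalent:
\begin{enumerate}
\item[(a)] $Q\cong G/N$, where $G$ is a compactly generated expansive t.d.l.c.\ group and $N$ is a dense normal subgroup;
\item[(b)] $Q\cong G/N$, where $G\in\Sclass$ and $N$ is a non-trivial normal subgroup;
\item[(c)] $Q$ is an abstract quotient of an admissible profinite group.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{finite}
Let $F$ be a finite group.
\begin{enumerate}
\item[(a)] $F$ is an abstract quotient of a group in $\Sclass$ if and only if $F$ is soluble.
\item[(b)] Every abstract homomorphism from a compactly generated expansive t.d.l.c.\ group onto $F$ is continuous modulo the soluble radical of $F$.
\end{enumerate}
\end{corollary}

\begin{remark}
Theorem~\ref{main} contains a positive answer to \cite[Question~1]{CRW2} and measures exactly how far abstract simplicity can fail. For example, if $Q$ is the free pro-$p$ group of countable rank, we get one group in $\Sclass$ which maps onto every second countable pro-$p$ group. The implication (a)$\Rightarrow$(c) is a non-compact counterpart of the results of Nikolov and Segal \cite{NS} on abstract quotients of compact groups, with expansiveness in place of topological finite generation. Some such hypothesis is needed: an ultrafilter gives a discontinuous map from $F^{\N}$ onto $F$ for every finite group $F\ne1$.
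\end{remark}

Although the quotients can be far from abelian, their existence is always detected by an abelian one.

\begin{theorem}\label{perfect}
A group $G\in\Sclass$ is abstractly simple if and only if $G=[G,G]$.
\end{theorem}

The groups considered in \cite{CER,Ma} turn out to be abstractly simple for a reason which involves neither root groups nor finite generation.

\begin{theorem}\label{BN}
Let $G$ be a topologically simple t.d.l.c.\ group having a BN-pair of finite rank in which $B$ is compact and open. Then $G$ is abstractly simple.
\end{theorem}

The proofs are organized as follows. In Section~3 we show that a dense normal subgroup of $G$ contains a certain compact subgroup $E$, and that $E$ accounts for all but finitely many non-abelian composition factors of a compact open subgroup. This gives the implication (a)$\Rightarrow$(c). The first step extends the theorem of \cite{CRW1} in the sense that the powers of one element are replaced by an arbitrary path in a Cayley-Abels graph. Theorems~\ref{perfect} and~\ref{BN} are deduced in Section~4.

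The converse takes two steps. In Section~5 we use free profinite groups to realize every admissible group as a \emph{continuous} quotient of a compactly generated expansive group. In Section~6 we turn this into a discontinuous quotient of a group in $\Sclass$ acting on a Cantor set. That section adapts the methods of Nekrashevych \cite{Ne} and of Garrido and Reid \cite{GR} for full groups. Trees of infinite valency were used earlier to construct groups in $\Sclass$ by Smith \cite{Sm}, and recently in \cite{Ca}. The groups of \cite{GR} are locally direct products, which forces abstract simplicity. Ours are locally fibre products over the prescribed admissible group.

\medskip
\noindent\textbf{Conventions.} Topological groups are Hausdorff. The symbols $\la\cdot\ra$ and $[G,G]$ denote abstractly generated subgroups, and normal subgroups are not assumed to be closed. We put $[a,b]=aba^{-1}b^{-1}$ and $\N=\{0,1,2,\dots\}$.

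\section{Preliminaries}

\subsection{Cayley-Abels graphs}\label{CA}

Let $G$ be a compactly generated t.d.l.c.\ group and $U$ a compact open subgroup. Then $G/U$ is the vertex set of a $G$-invariant connected locally finite graph, called a Cayley-Abels graph (see \cite{KM}). Let $o$ be the vertex $U$, and let $y_1,\dots,y_d$ be its neighbours. If $g_io=y_i$ for each $i$, then $G=\la g_1,\dots,g_d\ra U$ by connectedness.

We write $G(x,r)$ for the pointwise stabilizer of the ball of radius $r$ about the vertex $x$. If $U$ has trivial core, the groups $G(o,r)$ form a base of neighbourhoods of $1$. In that case $U$ is second countable. Its order involves only primes at most $d$, because $G(o,r)/G(o,r+1)$ embeds in a power of $\Sym(d)$.

If $G\in\Sclass$, every compact open subgroup has trivial core, since an infinite profinite group is not topologically simple. Also $G$ is non-abelian.

\subsection{Extending a topology}\label{top}

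Let $K$ be a profinite group contained in an abstract group $P$. Suppose that $P$ is generated by elements each of which conjugates some open subgroup of $K$ homeomorphically onto an open subgroup of $K$. It is standard that $P$ then has a unique group topology in which $K$, with its given topology, is open. All HNN extensions below are topologized in this way.

\begin{lemma}\label{double}
Let $K$ be a compact open subgroup of a t.d.l.c.\ group $P$, with core $R$. Let $P^+=\la P,e\mid eke^{-1}=k\ \text{for }k\in K\ra$. Then $R$ is normal in $P^+$, and every open subgroup of $K$ containing $R$ contains $K\cap wKw^{-1}$ for some $w\in P^+$.
\end{lemma}

\begin{proof}
The first claim is clear. By compactness, the given open subgroup contains $K\cap\bigcap_{i=1}^n g_iKg_i^{-1}$ for some $g_i\in P$. Put $w=(g_1eg_1^{-1})\cdots(g_neg_n^{-1})$, and suppose that $k$ and $w^{-1}kw$ lie in $K$. The only possible pinch in the word $w^{-1}kw$ is the middle one, so Britton's lemma gives $g_1^{-1}kg_1\in K$. Then $k$ commutes with $g_1eg_1^{-1}$, and by induction $k\in g_iKg_i^{-1}$ for all $i$.
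\end{proof}

\subsection{Composition factors of profinite groups}

The following is a profinite form of an idea of Wielandt \cite{Wie}. Let $W$ be a profinite group. Consider pairs $(K,K')$ of open subnormal subgroups of $W$ with $K'\lhd K$ and $K/K'$ non-abelian simple. Let $\mathcal F(K,K')$ be the family of open subnormal subgroups of $K$ which map onto $K/K'$.

This family is closed under finite intersections. Indeed, take subnormal chains $(S_i)$ and $(T_j)$ descending from $S_0=T_0=K$ to two of its members. We have
\[
[S_{i-1}\cap T_j,\ S_i\cap T_{j-1}]\le S_i\cap T_j
\]
and $K/K'$ is perfect, so $S_i\cap T_j$ maps onto $K/K'$ by induction on $i+j$. By compactness, the intersection $J(K,K')$ of the whole family also maps onto $K/K'$. We call the non-trivial subgroups $J(K,K')$ the \emph{atoms} of $W$.

\begin{lemma}\label{atoms}
Let $S$ be an open normal subgroup of $W$.
\begin{enumerate}
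\item[(a)] The atoms of $S$ are the atoms of $W$ which are contained in $S$.
\item[(b)] Only finitely many atoms of $W$ are not contained in $S$.
\item[(c)] If a closed normal subgroup $E$ contains all atoms of $W$, then $W/E$ is prosoluble.
\end{enumerate}
\end{lemma}

\begin{proof}
For $T\in\mathcal F(K,K')$, the family $\mathcal F(T,T\cap K')$ consists of the members of $\mathcal F(K,K')$ lying in $T$. Hence
\begin{equation}\label{restrict}
J(T,T\cap K')=J(K,K').
\end{equation}

(a) A pair for $S$ is also a pair for $W$. Conversely, if $J(K,K')\le S$, apply \eqref{restrict} with $T=K\cap S$.

(b) If $J(K,K')\not\le S$, then the normal subgroup $K\cap S$ of $K$ does not map onto $K/K'$, so it lies in $K'$. Then $K\cap K'S=K'$, and \eqref{restrict} gives $J(K,K')=J(KS,K'S)$. Only finitely many subgroups contain $S$.

(c) Otherwise there is a pair with $E\le K'$, and then $J(K,K')\not\le E$.
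\end{proof}

We also recall a known fact, with its short proof.

\begin{lemma}\label{hall}
Every finite abstract quotient $F$ of a prosoluble group $A$ is soluble.
\end{lemma}

\begin{proof}
For a prime $p$, write $A=SS'$ with $S$ a Sylow pro-$p$ subgroup and $S'$ a Hall pro-$p'$ subgroup. The $q$-th power map is onto on $S$ for every prime $q\ne p$, and the $p$-th power map is onto on $S'$. So the images of $S$ and $S'$ in $F$ are a $p$-group and a $p'$-group. Thus $F$ has a $p$-complement for every $p$, and it is soluble by P.~Hall's theorem.
\end{proof}

\section{Dense normal subgroups of expansive groups}

In this section $G$ is a compactly generated t.d.l.c.\ group and $U$ is a compact open subgroup with trivial core. We use the notation of Section~\ref{CA}. A \emph{path} is any sequence of vertices in which consecutive terms are adjacent.

\begin{definition}
An element $h\in U$ is \emph{vanishing} if there are a path $o=x_0,x_1,x_2,\dots$ and integers $r_n\ge2$ with $r_n\to\infty$ such that $h\in G(x_n,r_n)$ for all $n$. We call $(r_n)$ a sequence of \emph{radii} for $h$. Let $E$ be the closed subgroup generated by the vanishing elements.
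\end{definition}

Inverses and $U$-conjugates of a vanishing element are vanishing with the same radii. In particular, $E$ is normal in $U$.

\begin{theorem}\label{E}
The following hold:
\begin{enumerate}
\item[(a)] Every dense normal subgroup $N$ of $G$ contains $E$.
\item[(b)] For large $r$, the group $G(o,r)/(E\cap G(o,r))$ is admissible.
\item[(c)] If $G$ is not discrete, then $E\ne1$.
\end{enumerate}
\end{theorem}

We first draw the consequences announced in the introduction.

\begin{proof}[Proof of Theorem~\ref{main}, (b)$\Rightarrow$(a)$\Rightarrow$(c)]
The first implication is immediate. If $N$ is dense, then $G=N\,G(o,r)$ for every $r$. So $G/N$ is a quotient of the group in Theorem~\ref{E}(b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{finite}]
Part (a) follows from Theorem~\ref{main} and Lemma~\ref{hall}. For (b), let $N$ be the kernel. Its closure $\overline N$ has finite index, so it is open and compactly generated. It is also expansive: intersect it with the conjugates of $U$ by a set of coset representatives. By the implication (a)$\Rightarrow$(c) and Lemma~\ref{hall}, the normal subgroup $\overline N/N$ of $F$ is soluble. Hence the open subgroup $\overline N$ maps into the soluble radical.
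\end{proof}

\begin{proof}[Proof of Theorem~\ref{E}]
(a) Since $N$ is dense, we can choose $g_i\in N$ with $g_io=y_i$. For $z\in G(o,2)$ put $c_i(z)=[g_i,z]$, which lies in $N\cap G(o,1)$. The set
\[
Y=\{c_1(z_1)c_2(z_2)\cdots c_d(z_d)\mid z_1,\dots,z_d\in G(o,2)\}
\]
is a compact subset of $N\cap G(o,1)$ containing $1$.

Let $h$ be vanishing along the path $(x_n)$ with radii $(r_n)$, and let $y\in Y$. We claim that $hy=h'y'$, where $y'\in Y$ and $h'$ is vanishing with the shifted radii $(r_{n+1})$. Let $i$ be the index with $x_1=y_i$. Write $y=a\,c_i(z)\,b$, where $a$ and $b$ are the products of the earlier and the later factors. Since $a$ fixes $y_i$, the element
\[
k=g_i^{-1}a^{-1}hag_i
\]
is vanishing along the path $(g_i^{-1}a^{-1}x_{n+1})_{n\ge0}$, with radii $(r_{n+1})$. In particular $k\in G(o,2)$. We have $c_i(kz)=(a^{-1}ha)\,c_i(z)\,k^{-1}$, and therefore
\[
hy=a\,c_i(kz)\,k\,b=y'\cdot b^{-1}kb,\qquad\text{where } y'=a\,c_i(kz)\,b\in Y.
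\]
The claim follows, with $h'$ a $U$-conjugate of $k$.

Iterating the claim gives $hy\in G(o,r_n)Y$ for every $n$. As $Y$ is closed, $hy\in Y$. So the closed monoid $\{u\in U\mid uY\subseteq Y\}$ contains all vanishing elements, and hence contains $E$. Thus $E\subseteq EY\subseteq Y\subseteq N$.

(b) Put $W=G(o,2)$. Choose a finite symmetric set $\Sigma\subseteq G$ with $\Sigma o=\{y_1,\dots,y_d\}$. Form a locally finite graph whose vertices are the atoms of $W$, joining $J$ to $s^{-1}Js$ whenever $s\in\Sigma$ and both groups are atoms of $W$.

We claim that this graph has finitely many components. Let $J$ be an atom, let $r$ be maximal with $J\le G(o,r)$, and suppose that $r\ge3$. For $s\in\Sigma$, the group $G(o,3)$ is open and normal both in $W$ and in $G(so,2)=sWs^{-1}$. By Lemma~\ref{atoms}(a), $s^{-1}Js$ is an atom of $W$. Choose $s$ so that $so$ is at distance $r$ from a vertex moved by $J$. Then $s^{-1}Js\not\le G(o,r)$. By induction on $r$, every component contains an atom which is not contained in $G(o,3)$. The claim now follows from Lemma~\ref{atoms}(b).

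Consequently all but finitely many atoms lie in infinite components. Such an atom $J$ begins an infinite path of distinct atoms $J_n=t_n^{-1}Jt_n$, where $t_n=s_1\cdots s_n$ and $s_j\in\Sigma$. Let $r_n\ge2$ be maximal with $J_n\le G(o,r_n)$. By Lemma~\ref{atoms}(b), $r_n\to\infty$. Since $J\le G(t_no,r_n)$, every element of $J$ is vanishing.

So $E$ contains all but finitely many atoms of $W$. For large $r$, none of the exceptions lies in $G(o,r)$. By Lemma~\ref{atoms}(a) and (c), the group $G(o,r)/(E\cap G(o,r))$ is prosoluble. It is admissible by Section~\ref{CA}.

(c) We use the compactness argument that produces asymptotic pairs in expansive dynamical systems. Given $m$, choose $1\ne h\in G(o,m+2)$, and let $r$ be maximal with $h\in G(o,r)$. Take a geodesic from $o$ to a vertex $v$ at distance $r+1$ which is moved by $h$. For $0\le n\le m$, let $x_n$ be the vertex of this geodesic at distance $n+3$ from $v$. Then $h\in G(x_n,n+2)$ and $h\notin G(x_0,3)$. After conjugating, we may assume that $x_0=o$.

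Now let $m\to\infty$. The set $G(o,2)\setminus G(o,3)$ is compact and the graph is locally finite, so along a subsequence both the elements and the paths converge. The limit is a non-trivial vanishing element.
\end{proof}

\section{Criteria for abstract simplicity}

In this section $G\in\Sclass$. Let $\psi$ be a continuous homomorphism from a compact open subgroup of $G$ to an abelian topological group. We call $\psi$ \emph{locally invariant} if for every $g\in G$ we have $\psi(gvg^{-1})=\psi(v)$ for all $v$ sufficiently close to $1$.

\begin{proposition}\label{germ}
Suppose that $G$ is not abstractly simple. Then $G\ne[G,G]$. Moreover, there is a locally invariant homomorphism from a compact open subgroup of $G$ onto an infinite abelian profinite group.
\end{proposition}

Since $G$ is non-abelian, this proves Theorem~\ref{perfect}. We now deduce Theorem~\ref{BN}, and prove the proposition afterwards.

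\begin{proof}[Proof of Theorem~\ref{BN}]
We may assume that $G$ is not discrete, so that $G\in\Sclass$. Let $K_1,\dots,K_n$ be the standard parabolic subgroups with finite Weyl group. They are compact and open. The group $G$ is the amalgam of the $K_i$ along their intersections, because the Davis realization of its building is simply connected (see \cite{Da} and \cite[II.12]{BH}).

Suppose that $G$ is not abstractly simple. Let $\psi$, defined on $W$, be given by Proposition~\ref{germ}. Embed its image in $D=(\mathbb R/\Z)^{\N}$. We may replace $D$ by its quotient by a finite subgroup at any time: $D$ remains divisible, and $\psi$ keeps an infinite image.

Since $W\cap K_i$ has finite index in $K_i$ and preserves $\psi$, there is an open normal subgroup $W_i\le W$ of $K_i$ on which $\psi$ is invariant under conjugation by $K_i$. The group $K_i/\ker(\psi|_{W_i})$ has centre of finite index, so its derived subgroup is finite by Schur's theorem. Hence $\psi(W_i\cap[K_i,K_i])$ is finite, and we may assume that it is trivial for all $i$. By divisibility, $\psi|_{W_i}$ then extends to a homomorphism $\psi_i\colon K_i\to D$.

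The difference $\psi_i-\psi_j$ is trivial on an open subgroup of $K_i\cap K_j$, so it has finite image. We may therefore assume that $\psi_i=\psi_j$ on $K_i\cap K_j$ for all $i,j$. The $\psi_i$ now define a homomorphism $G\to D$ which agrees with $\psi$ near $1$. It is continuous and non-trivial. This is impossible, because $G$ is topologically simple and non-abelian.
\end{proof}

\begin{remark}
The proof applies to every group in $\Sclass$ which is the amalgam of finitely many compact open subgroups along their intersections.
\end{remark}

\begin{proof}[Proof of Proposition~\ref{germ}]
Let $U$ and $E$ be as in Section~3, and let $M$ be the normal closure of $E$ in $G$. By Theorem~\ref{E}, $M$ is dense, and it is proper because $G$ has a proper dense normal subgroup. Choose $g_i\in M$ with $g_io=y_i$.

\emph{Step 1: a commensurated subgroup} (compare \cite[\S1.5]{CRW2}). Let $\mathcal L$ be the family of closed normal subgroups of $U$ contained in $M$. It is closed under products. For $L\in\mathcal L$, let $G_L$ be the set of $g\in G$ such that $gvg^{-1}\in Lv$ for all $v$ close to $1$. This is a subgroup, and it increases with $L$.

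Given $x\in G$, let $V\le xUx^{-1}$ be an open normal subgroup of $U$. The group $xEx^{-1}\cap V$ is normal in $V$, so the product $L$ of its finitely many $U$-conjugates belongs to $\mathcal L$. For $g\in xEx^{-1}$ and $v$ close to $1$ we have $[g,v]\in xEx^{-1}\cap V$. Thus $xEx^{-1}\le G_L$.

It follows that we can fix $L\in\mathcal L$ with $E\le L$ and $g_1,\dots,g_d\in G_L$. Each $g_i^{\pm1}$ conjugates an open subgroup of $L$ into $L$. Since $G=\la g_1,\dots,g_d\ra U$, the subgroup $L$ is commensurated by $G$.

As $G/U$ is countable, $L$ has countably many conjugates. These generate $M$, so $M$ is generated by $L$ and a countable set. Every double coset $LgL$ is a finite union of cosets of $L$. Hence $L$ has countable index in $M$.

\emph{Step 2: the quotient $G/M$.} By Theorem~\ref{E}(b), there is an open subgroup $W$ of $U$ such that $A=W/(L\cap W)$ is prosoluble. The image $A_0$ of $M\cap W$ is a countable dense normal subgroup of $A$, and $G/M\cong A/A_0$. Since $M\ne G$, the group $A$ is infinite. The centralizer of an element of $A_0$ is closed and of countable index in $A$, so it is open by Baire's theorem.

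We claim that $A^{\rm ab}=A/\overline{[A,A]}$ is infinite. Otherwise some finite subset of $A_0$, invariant under conjugation, generates $A^{\rm ab}$. Its closed normal closure has a prosoluble quotient with trivial abelianization, so the set generates $A$ topologically. Then the centre of $A$ is open, and $[A,A]$ is finite by Schur's theorem. This makes $A$ finite, a contradiction.

\emph{Step 3: conclusion.} The group $A^{\rm ab}$ is uncountable, so its quotient by the image of $A_0$ is a non-trivial abelian quotient of $G$. Let $\psi\colon W\to A^{\rm ab}$ be the natural map. The elements $g$ with $\psi(gvg^{-1})=\psi(v)$ for $v$ close to $1$ form a subgroup containing $W$ and all the $g_i$. This subgroup is open and vertex-transitive, so it has finite index. By topological simplicity it is equal to $G$.
\end{proof}

\section{Prosoluble groups as continuous quotients}

We now begin the proof of the implication (c)$\Rightarrow$(b). The aim of this section is the following result.

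\begin{theorem}\label{P}
Let $A$ be an admissible group. There are a compactly generated t.d.l.c.\ group $P$, a compact open subgroup $K$ and a continuous homomorphism $\chi\colon P\to A$ such that $\chi(K)=A$ and the groups $K\cap gKg^{-1}$, $g\in P$, form a base of neighbourhoods of $1$.
\end{theorem}

In this section all profinite groups are second countable and all maps between them are continuous. A \emph{basis} of a free profinite group is a countably infinite basis converging to $1$.

\subsection{Stable epimorphisms}

An epimorphism from a free profinite group is \emph{stable} if its kernel contains infinitely many elements of some basis. Every profinite group is the target of a stable epimorphism, and a stable epimorphism followed by any epimorphism is stable.

\begin{lemma}\label{stable}
Let $\alpha\colon\Phi\to H$ be stable.
\begin{enumerate}
\item[(a)] If $\beta\colon\Phi'\to H$ is stable, then $\alpha=\beta\theta$ for some isomorphism $\theta\colon\Phi\to\Phi'$.
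\item[(b)] If $H'\le H$ is open, then the restriction $\alpha^{-1}(H')\to H'$ is stable.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose bases $\{x_i,y_i\}_{i\in\N}$ of $\Phi$ and $\{x_i',y_i'\}_{i\in\N}$ of $\Phi'$ with $\alpha(y_i)=1$ and $\beta(x_i')=1$. The closed subgroup generated by the $x_j$ maps onto $H$, so it contains elements $w_i\to1$ with $\alpha(w_i)=\beta(y_i')$. Then $\{x_i,y_iw_i\}$ is a basis of $\Phi$, and $\alpha$ maps it to the family $\{\alpha(x_i),\beta(y_i')\}$. Symmetrically, $\Phi'$ has a basis $\{x_i'w_i',y_i'\}$ which $\beta$ maps to the same family. Let $\theta$ match these two bases.

(b) An open subgroup of $\Phi$ is free on the Schreier generators attached to a Schreier transversal \cite[Theorem~3.6.2]{RZ}. These generators include every element of the original basis that lies in the subgroup.
\end{proof}

\subsection{The core of a universal example}

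Fix an integer $m\ge2$ divisible by every prime involved in $A$, and put $C=\Z/m\Z$. An \emph{$A$-group} is a profinite group $H$ together with an epimorphism $\chi_H\colon H\to A$. An \emph{$A$-map} is a homomorphism compatible with these epimorphisms.

Choose a stable epimorphism $(\chi,\lambda)\colon\Phi\to A\times C$, and put $\Phi_1=\ker\lambda$. By Lemma~\ref{stable}, there is an $A$-isomorphism $t\colon\Phi_1\to\Phi$. Let $\Theta$ be a countable subgroup of the group $\Aut_A(\Phi)$ of $A$-automorphisms which is dense for uniform convergence. Define the HNN extension
\[
P_1=\la\,\Phi\rtimes\Theta,\ t\mid txt^{-1}=t(x)\ \text{ for } x\in\Phi_1\ra ,
\]
with $\Phi$ as a compact open subgroup. Let $R$ be the core of $\Phi$ in $P_1$. Thus $R$ is the largest normal subgroup of $\Phi$ which is $\Theta$-invariant, lies in $\Phi_1$ and satisfies $t(R)=R$. It is closed, so it is invariant under all of $\Aut_A(\Phi)$.

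\begin{proposition}\label{core}
We have $\chi(R)=1$.
\end{proposition}

To prove this we extend $R$ to all $A$-groups. Let $H$ be an $A$-group. By Lemma~\ref{stable}(a), there is a stable $A$-epimorphism $\alpha\colon\Phi\to H$, and it is unique up to $\Aut_A(\Phi)$. So the closed subgroup $R[H]=\alpha(R)$ of $H$ is well defined.

\begin{lemma}\label{radical}
The following hold:
\begin{enumerate}
\item[(a)] An $A$-epimorphism $H\to H'$ maps $R[H]$ onto $R[H']$.
\item[(b)] If $\mu\colon H\to C$ is a homomorphism such that $(\chi_H,\mu)$ maps $H$ onto $A\times C$, then $R[H]=R[\ker\mu]$. In particular, $R[H]\le\ker\mu$.
\item[(c)] $R[\Phi]=R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate from the definition.

(b) By Lemma~\ref{stable}(a), we may choose a stable $\alpha$ with $(\chi_H,\mu)\alpha=(\chi,\lambda)$. Then $\alpha^{-1}(\ker\mu)=\Phi_1$. By Lemma~\ref{stable}(b), $\alpha t^{-1}\colon\Phi\to\ker\mu$ is a stable $A$-epimorphism. Hence $R[\ker\mu]=\alpha t^{-1}(R)=\alpha(R)$.

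(c) Let $V$ be an open normal subgroup of $\Phi$. It contains almost all elements of any basis, so the quotient map $\Phi\to\Phi/(V\cap\ker\chi)$ is a stable $A$-epimorphism. By (a), the groups $R[\Phi]$ and $R$ have the same image under it. Thus $R[\Phi]V=RV$ for all $V$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{core}]
Form $P_1^+$ from the pair $(P_1,\Phi)$ as in Lemma~\ref{double}. Extend $\chi$ to $P_1^+$ by sending $\Theta$, $t$ and $e$ to $1$. Let $\Xi=P_1^+/\Phi$, a countable set. For $\xi\in\Xi$, let $S_\xi$ be its stabilizer in $P_1^+$, and put
\[
H_\xi=C^{\Xi}\rtimes S_\xi\ \le\ C^\Xi\rtimes P_1^+ .
\]
This is an $A$-group, by means of $\chi$ on the second factor.

\emph{Step 1: the subgroup $R[H_\xi]$ does not depend on $\xi$.} It suffices to compare $\xi=g\Phi$ with $\xi'=gs\Phi$, where $s\in\Phi\cup\Theta\cup\{e,t^{-1}\}$. If $s\ne t^{-1}$, then $H_\xi=H_{\xi'}$. If $s=t^{-1}$, then $S_{\xi'}=g\Phi_1g^{-1}$. So $H_{\xi'}$ is the kernel of the map $(f,x)\mapsto\lambda(g^{-1}xg)$ on $H_\xi$, and Lemma~\ref{radical}(b) applies.

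\emph{Step 2: every continuous cocycle $c\colon\Phi\to C^\Xi$ vanishes on $R$.} The map $(f,x)\mapsto f(\xi)$ is a homomorphism $H_\xi\to C$ to which Lemma~\ref{radical}(b) applies. So it vanishes on $R[H_\xi]$. By Step~1, every element of $R[C^\Xi\rtimes\Phi]$ therefore has first coordinate $0$. Parts (a) and (c) of Lemma~\ref{radical} now give
\[
R[C^\Xi\rtimes\Phi]=\{0\}\times R.
\]
This subgroup is preserved by the $A$-automorphism $(f,x)\mapsto(f+c(x),x)$. Hence $c(R)=0$.

\emph{Step 3: every continuous homomorphism $\psi\colon R\to C$ is trivial.} Choose an open normal subgroup $V$ of $\Phi$ with $\psi(R\cap V)=0$. Extend $\psi$ to $RV$ by making it trivial on $V$. By Lemma~\ref{double}, there is $\xi\in\Xi$ with $R\le\Phi\cap S_\xi\le RV$. For $\eta$ in the finite orbit $\Phi\xi$, choose $b_\eta\in\Phi$ with $b_\eta\xi=\eta$, taking $b_\xi=1$. Define
\[
c(x)(\eta)=\psi\bigl(b_\eta^{-1}\,x\,b_{x^{-1}\eta}\bigr)\quad\text{for }\eta\in\Phi\xi,\qquad c(x)(\eta)=0\quad\text{otherwise}.
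\]
This is a continuous cocycle. For $x\in R$, Step~2 gives $\psi(x)=c(x)(\xi)=0$.

Finally, every non-trivial closed subgroup of $A$ has a continuous quotient of prime order dividing $m$. So Step~3 forces $\chi(R)=1$.
\end{proof}

\subsection{Passing to a compactly generated group}

The group $P_1$ need not be compactly generated. We correct this by a device of B.~H.~Neumann and H.~Neumann \cite{NN}.

\begin{proof}[Proof of Theorem~\ref{P}]
Enumerate $\Theta$ as $(\theta_j)_{j\in\Z}$, and consider the $A$-group
\[
K'=\{(x_j)\in\Phi^{\Z}\mid \chi(x_j)\text{ does not depend on }j\}.
\]
Let $\sigma$ be the shift of $K'$, and let $\theta$ be the automorphism $(x_j)\mapsto(\theta_j(x_j))$. Let $t'$ be the isomorphism from the open subgroup $\{(x_j)\in K'\mid x_0\in\Phi_1\}$ onto $K'$ which applies $t$ to the coordinate $x_0$. All three are $A$-maps.

Let $P_2$ be the HNN extension of $K'$ with three stable letters inducing $\sigma$, $\theta$ and $t'$. It is compactly generated, and $\chi$ extends to $P_2$ by sending the stable letters to $1$. Let $R'$ be the core of $K'$ in $P_2$, and let $R''\le\Phi$ be its projection to the coordinate $0$.

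The group $R''$ is normal in $\Phi$, lies in $\Phi_1$ and satisfies $t(R'')=R''$. It is $\Theta$-invariant, because each $\theta_j$ is induced on the coordinate $0$ by a conjugate of $\theta$ under a power of $\sigma$. Hence $R''\le R$, and $\chi(R')=1$ by Proposition~\ref{core}.

So $\chi$ factors through $P_2/R'$, in which $K=K'/R'$ has trivial core. Take $P=(P_2/R')^+$ as in Lemma~\ref{double}, with $\chi(e)=1$.
\end{proof}

\section{Construction of topologically simple groups}

\begin{theorem}\label{G}
Let $A$ be an infinite admissible group, and let $A_0$ be a countable dense normal subgroup of $A$. There is a group $G\in\Sclass$ with an abstractly simple normal subgroup $M$ such that every non-trivial normal subgroup of $G$ contains $M$, and $G/M\cong A/A_0$.
\end{theorem}

We first explain how this completes the proof of the main theorem.

\begin{proof}[Proof of Theorem~\ref{main}, (c)$\Rightarrow$(b)]
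Let $Q$ be a quotient of an admissible group $A'$, which we may take to be non-trivial. Let $(V_n)$ be a decreasing base of open normal subgroups of $A'$. Put $A=\prod_nA'/V_n$ and $A_0=\bigoplus_nA'/V_n$. Fix a non-principal ultrafilter on $\N$, and send $(a_nV_n)\in A$ to the limit of $(a_n)$ along it. This is a well-defined surjective homomorphism $A\to A'$ which is trivial on $A_0$. So $Q$ is a quotient of $A/A_0$, and Theorem~\ref{G} applies.
\end{proof}

The rest of the section is devoted to Theorem~\ref{G}. Let $P$, $K$ and $\chi$ be given by Theorem~\ref{P}.

\subsection{The compact group}

Let $\Omega=P/K\sqcup\N$, with $P$ acting trivially on $\N$. Write $\omega_*$ for the coset $K$. The group $K$ acts faithfully on $\Omega$ with finite orbits, and it fixes $\omega_*$. Since $P=(\ker\chi)K$, Section~\ref{CA} provides a finitely generated subgroup $\Delta\le\ker\chi$ which is transitive on $P/K$.

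Let $\Omega^*$ be the rooted tree of finite words in $\Omega$, and let $X=\Omega^*\sqcup\Omega^{\N}$. For $v\in\Omega^*$, the \emph{cone} $vX$ is the set of words with prefix $v$. The cones and their complements generate a compact metrizable topology on $X$. Every non-empty open set contains a cone, so $X$ is a Cantor set in which $\Omega^*$ is dense.

Let $T\subset\Omega^*$ be finite, non-empty and closed under taking prefixes. For $v\in T$, let $Y_v$ be the set of words whose longest prefix in $T$ is $v$. The sets $Y_v$ form a clopen partition of $X$, and every finite clopen partition is refined by one of this form.

An automorphism $u$ of the rooted tree extends to a homeomorphism of $X$. It has \emph{labels} $u_v\in\Sym(\Omega)$ and \emph{sections} $u|_v$, defined by $u(v\omega)=u(v)\,u_v(\omega)$ and $u(vx)=u(v)\,u|_v(x)$. Put
\[
U=\{u\mid u_v\in K\text{ for all }v,\text{ and }\chi(u_v)\text{ does not depend on }v\},
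\]
and denote the common value by $\chi(u)$. Then $U$ is a profinite group, and $\chi\colon U\to A$ is a continuous epimorphism. The topology of $U$ is induced by the usual group topology of $\Homeo(X)$, for which the stabilizers of clopen sets form a subbase at $1$. Let
\[
L=\ker(\chi\colon U\to A),\qquad U_0=\{u\in U\mid\chi(u)\in A_0\}.
\]
The subgroup $U_0$ is dense in $U$.

\subsection{Further homeomorphisms}

We introduce three kinds of homeomorphisms of $X$.

\emph{(1) Permutations of the first letter.} Let $\Delta$ act on the first letter of each non-empty word. Let $\tau$ act in the same way by the transposition of $\omega_*$ and $0$.

\emph{(2) Thompson's group.} Define $s_0(x)=0x$. Let $s_1$ replace the first letter $n$ by $n+1$ if it lies in $\N$, and fix all other words. Then $X=s_0X\sqcup s_1X$. For $a,b\in\Homeo(X)$, define $a\oplus b$ by $(a\oplus b)s_0=s_0a$ and $(a\oplus b)s_1=s_1b$. Since $K$ fixes $\N$ pointwise,
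\begin{equation}\label{split}
U=\{a\oplus b\mid a,b\in U,\ \chi(a)=\chi(b)\},\qquad \chi(a\oplus b)=\chi(a).
\end{equation}
For a binary word $\alpha$, let $s_\alpha$ be the corresponding product of $s_0$ and $s_1$. Two complete binary prefix codes $(\alpha_i)$ and $(\beta_i)$ of the same size define a homeomorphism $s_{\alpha_i}x\mapsto s_{\beta_i}x$. These homeomorphisms form a group $\mathsf V$. It is an image of Thompson's group $V$, so it is finitely generated \cite{CFP}.

\emph{(3) An element which records $A_0$.} As in Section~4, every element of $A_0=\{a_1,a_2,\dots\}$ has open centralizer in $A$. The point stabilizers $K_\omega$ form a base of neighbourhoods of $1$ in the infinite group $K$. So we can choose points $\omega_j$, in $K$-orbits of strictly increasing size, such that $\chi(K_{\omega_j})$ centralizes $a_j$. Put $\phi(k\omega_j)=\chi(k)a_j\chi(k)^{-1}$, and $\phi=1$ on the remaining orbits. Then $\phi\colon\Omega\to A_0$ is onto, and
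\begin{equation}\label{equiv}
\phi(k\omega)=\chi(k)\phi(\omega)\chi(k)^{-1}\qquad(k\in K,\ \omega\in\Omega).
\end{equation}
Choose $r_\omega\in U_0$ with $\chi(r_\omega)=\phi(\omega)$. Define a tree automorphism $\rho$ by $\rho(\omega x)=\omega\,r_\omega(x)$.

\medskip
Let $\Lambda=\la\Delta,\tau,\mathsf V,\rho\ra$, a finitely generated group, and let $H=\la\Lambda,L\ra$. A \emph{chart} is an injective map $X\to X$ which agrees with an element of $H$ near each point. Charts have clopen images and form a monoid. Let $F$ be the group of bijective charts.

If the charts $f$ and $f'$ have disjoint images, the \emph{swap} $(f,f')\in F$ is the involution which exchanges $f(x)$ and $f'(x)$ for all $x$ and fixes all other points. We have $g(f,f')g^{-1}=(gf,gf')$ for $g\in F$. Let $M$ be the normal subgroup of $F$ generated by all swaps. The group we want is $G=MU$.

\begin{proposition}\label{four}
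The following hold:
\begin{enumerate}
\item[(a)] If $g\in F$, then $gug^{-1}\in Lu$ for all $u\in U$ sufficiently close to $1$.
\item[(b)] $U$ normalizes $M$, and $M\cap U=U_0$.
\item[(c)] $M$ is generated by $L$ and a finite set.
\item[(d)] Every non-trivial subgroup of $\Homeo(X)$ normalized by $M$ contains $M$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{G}]
By (b), $G=MU$ is a group and $G/M\cong U/U_0\cong A/A_0$. Conjugation is continuous in $\Homeo(X)$. So by (a) and Section~\ref{top}, $G$ is a t.d.l.c.\ group in which $U$ is an infinite compact open subgroup. It is compactly generated by (c). The subgroup $M$ is dense, because $U_0$ is dense in $U$. By (d), $M$ is simple and lies in every non-trivial normal subgroup of $G$. Hence $G$ is topologically simple.
\end{proof}

\subsection{Proof of Proposition~\ref{four}}

The map $s_0$ agrees locally with elements of $\mathsf V$, so it is a chart. Let $\mathcal W$ be the monoid generated by $H$ and $s_0$. It consists of charts, and it contains $s_1\in\mathsf Vs_0$.

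\begin{lemma}\label{pieces}
The maps $p_v\colon x\mapsto vx$ belong to $\mathcal W$. Every non-empty clopen subset of $X$ is a finite disjoint union of sets $wX$ with $w\in\mathcal W$.
\end{lemma}

\begin{proof}
We have $p_n=s_1^ns_0$ for $n\in\N$ and $p_{\delta\omega_*}=\delta\tau s_0$ for $\delta\in\Delta$. This proves the first claim.

For the second, it suffices to treat the sets $Y_v=p_v\bigl(X\setminus\bigcup_{\omega\in S}\omega X\bigr)$, where $S\subset\Omega$ is finite. The transpositions $(n\ \,n+1)$ of the first letter lie in $\mathsf V$, and the transpositions $(0\ \,\delta\omega_*)$ are the elements $\delta\tau\delta^{-1}$. So $H$ contains all finitary permutations of the first letter. If such a permutation $h$ maps $\{0,\dots,|S|-1\}$ onto $S$, then $Y_v=p_vhs_1^{|S|}X$.
\end{proof}

Thus $X$ has arbitrarily fine partitions $X=\bigsqcup_n w_nX$ with $w_n\in\mathcal W$. For any such partition,
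\begin{equation}\label{subdivide}
(f,f')=\prod_n(fw_n,f'w_n).
\end{equation}

\begin{proof}[Proof of (a)]
Let $\mathcal C$ be the set of $g\in\Homeo(X)$ such that $gug^{-1}$ and $g^{-1}ug$ lie in $Lu$ for all $u\in U$ close to $1$. It is a group containing $L$. We check that it contains $\Lambda$. Let $u\in U$ have label $k$ at the root.

If $\delta\in\Delta$, then $\delta u\delta^{-1}$ has root label $\delta k\delta^{-1}$, and its first-level sections are those of $u$, permuted. It lies in $Lu$ as soon as $\delta k\delta^{-1}\in K$. The same argument applies to $\tau$, whose root label commutes with $K$.

Let $(\alpha_i)$ be a complete prefix code. By \eqref{split}, a homeomorphism $u'$ lies in $Lu$ exactly when $u's_{\alpha_i}=s_{\alpha_i}u_i$ with $u_i\in Lu$ for all $i$. Hence $\mathsf V$ preserves each coset $Lu$ under conjugation.

The element $\rho u\rho^{-1}$ has root label $k$, and its section at $\omega$ is $r_{k\omega}\,u|_\omega\,r_\omega^{-1}$. By \eqref{equiv}, the value of $\chi$ on this section is $\phi(k\omega)\chi(k)\phi(\omega)^{-1}=\chi(k)$. So $\rho u\rho^{-1}\in Lu$, and likewise for $\rho^{-1}$. Thus $H\le\mathcal C$.

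Now let $g\in F$. Choose $T$ so that on each $Y_v$, $v\in T$, the map $g^{-1}$ agrees with $h_v^{-1}$ for some $h_v\in H$. If $u$ is close enough to $1$, it preserves each set $g^{-1}Y_v$, and each $u^{(v)}=h_vuh_v^{-1}$ lies in $Lu$ and fixes $T$ pointwise. Then $gug^{-1}$ agrees with $u^{(v)}$ on $Y_v$.

Define $u'\in Lu$ by giving each finite word $w\in Y_v$ the label of $u^{(v)}$ at $w$. We show by induction on length that $u'$ agrees with $u^{(v)}$ on the finite words in $Y_v$. If this holds for $w\in Y_v$, then $u'(w\omega)=u^{(v)}(w\omega)$ for every letter $\omega$. Either $w\omega\in Y_v$, or $w\omega$ lies in $T$ and is fixed by both $u^{(v)}$ and $u^{(w\omega)}$. This completes the induction. Since finite words are dense, $gug^{-1}=u'$.
\end{proof}

\begin{proof}[Proof of (b)]
We have $r_\omega=p_\omega^{-1}\rho p_\omega\in F$ and $U_0=\bigcup_\omega r_\omega L$. Hence $U_0\le F$. By (a), there is an open subgroup $U_1$ of $U$ such that $ugu^{-1}\in Lg$ for all $u\in U_1$ and all $g$ in a finite generating set of $\Lambda$. So $U_1$ normalizes $H$. Since $U=U_0U_1$, the group $U$ normalizes the monoid of charts, and hence $M$.

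\emph{The inclusion $U_0\le M$.} We use an infinite repetition argument. For $g\in F$ and a chart $f$, let $g_f\in F$ act as $fgf^{-1}$ on $fX$ and trivially elsewhere. If $f$ and $f'$ have disjoint images, then $g_f$ and $g_{f'}$ are conjugate by $(f,f')$. So $g_{s_0}$, $g_{s_1}$, $g_{s_0s_0}$ and $g_{s_0s_1}$ have the same image $[g]$ in $F/M$. It follows that $[a\oplus b]=[a][b]$ for $a,b\in F$.

Given $u\in U_0$, let $\tilde u\in U_0$ have the same root label as $u$, the same sections at the letters in $P/K$, and section $u$ at every letter in $\N$. Then $\tilde u=u\oplus\tilde u$, so $[u]=1$. By \eqref{split}, every element of $U_0$ has the form $a_{s_0}b_{s_1}$ with $a,b\in U_0$. It therefore lies in $M$.

\emph{The inclusion $F\cap U\le U_0$.} Say that a homeomorphism $g$ is \emph{tame on the cone $vX$} if there are $v'\in\Omega^*$ and $u\in U_0$ with $g(vx)=v'u(x)$ for all $x$. Then $g$ is tame on every smaller cone, because the sections of $u$ lie in $U_0$. Call $g$ \emph{tame} if every non-empty open set contains a cone on which $g$ is tame. The tame homeomorphisms form a group.

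The elements of $L$ and $\Delta$, and also $\tau$ and $\rho$, are tame on every cone $\omega X$. The elements of $\mathsf V$ are tame because $s_\alpha(vx)=s_\alpha(v)x$ for every non-empty finite word $v$. So all elements of $H$ are tame, and hence so are all elements of $F$. A tame element of $U$ has a section in $U_0$, so it lies in $U_0$.
\end{proof}

\begin{proof}[Proof of (c)]
Put $e_1=s_0$, $e_2=s_1s_0$ and $e_3=s_1s_1$. Their images partition $X$. Let $\Sigma$ consist of $1$, $s_0$ and a finite symmetric generating set of $\Lambda$. Let $M_1$ be generated by $L$ and the finitely many swaps $(e_ia,e_j)$ with $a\in\Sigma$ and $i\ne j$. By (b), $M_1\le M$.

For $l\in L$ we have $l_{e_i}\in L$ by \eqref{split}, and this element conjugates $(e_i,e_j)$ to $(e_il,e_j)$. So $(e_ia,e_j)\in M_1$ for all $a\in\Sigma\cup L$. If $\{i,j,k\}=\{1,2,3\}$ and $w\in\mathcal W$, then $(e_iw,e_k)$ conjugates $(e_ka,e_j)$ to $(e_iwa,e_j)$. By induction, $(e_iw,e_j)\in M_1$ for all $w\in\mathcal W$ and $i\ne j$.

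Next, suppose that $e_iw$ and $e_jw'$ have disjoint images, where $w,w'\in\mathcal W$ and possibly $i=j$. Choose $k\notin\{i,j\}$. Then $(e_jw',e_k)$ conjugates $(e_iw,e_k)$ to $(e_iw,e_jw')$, so the latter is in $M_1$.

Finally, let $(f,f')$ be any swap. Choose a partition $X=\bigsqcup w_nX$ so fine that each piece is mapped by $f$ into some $e_iX$, with $e_i^{-1}f$ equal there to an element of $H$, and likewise for $f'$. Then $fw_n$ and $f'w_n$ lie in $\bigcup_i e_i\mathcal W$. By \eqref{subdivide}, $(f,f')\in M_1$.
\end{proof}

\begin{proof}[Proof of (d)]
This is the classical double commutator argument. Let $N$ be normalized by $M$, and let $1\ne n\in N$. Choose a non-empty clopen set $Z$ with $nZ\cap Z=\emptyset$. If $a,b\in M$ are supported in $Z$, then $[a,b]=[[a,n],b]\in N$.

Let $g$ and $g'$ be charts with disjoint images in $Z$. The swaps among $gs_0$, $gs_1$, $g's_0$ and $g's_1$ generate a copy of $\Sym(4)$ supported in $Z$. In it, $(g,g')$ is a double transposition, and hence a commutator. So $(g,g')\in N$.

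By \eqref{subdivide}, $M$ is generated by the swaps $(f,f')$ for which $fX\cup f'X$ does not contain $Z$. Given such a swap, use Lemma~\ref{pieces} to choose charts $g$ and $g'$ with disjoint images in $Z\setminus(fX\cup f'X)$. Then $(f,g)(f',g')$ conjugates $(g,g')$ to $(f,f')$. Hence $M\le N$.
\end{proof}

\begin{thebibliography}{CRW2}

\bibitem[BH]{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CFP]{CFP} J.~Cannon, W.~Floyd and W.~Parry, Introductory notes on Richard Thompson's groups, \emph{Enseign. Math.} 42 (1996), 215--256.

\bibitem[CM]{CM} P.-E.~Caprace and N.~Monod, Decomposing locally compact groups into simple pieces, \emph{Math. Proc. Cambridge Philos. Soc.} 150 (2011), 97--128.

\bibitem[CRW1]{CRW1} P.-E.~Caprace, C.~Reid and G.~Willis, Limits of contraction groups and the Tits core, \emph{J. Lie Theory} 24 (2014), 957--967.

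\bibitem[CRW2]{CRW2} P.-E.~Caprace, C.~Reid and G.~Willis, Locally normal subgroups of totally disconnected groups. Part II: Compactly generated simple groups, \emph{Forum Math. Sigma} 5 (2017), e12.

\bibitem[CER]{CER} L.~Carbone, M.~Ershov and G.~Ritter, Abstract simplicity of complete Kac-Moody groups over finite fields, \emph{J. Pure Appl. Algebra} 212 (2008), 2147--2162.

\bibitem[Ca]{Ca} I.~Castellano, J.~Fari\~na-Asategui, M.~E.~Garciarena, B.~Marchionna, M.~Quick, C.~Reid, S.~Smith, S.~Tornier, M.~Vannacci and J.~Wilson, Uncountably many local isomorphism types of compactly generated simple groups, arXiv:2609.17410.

\bibitem[Da]{Da} M.~Davis, Buildings are CAT(0), in \emph{Geometry and cohomology in group theory}, Cambridge Univ. Press, 1998, 108--123.

\bibitem[GR]{GR} A.~Garrido and C.~Reid, Locally compact piecewise full groups of homeomorphisms, arXiv:2501.00908.

\bibitem[KM]{KM} B.~Kr\"on and R.~M\"oller, Analogues of Cayley graphs for topological groups, \emph{Math. Z.} 258 (2008), 637--675.

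\bibitem[Ma]{Ma} T.~Marquis, Abstract simplicity of locally compact Kac-Moody groups, \emph{Compos. Math.} 150 (2014), 713--728.

\bibitem[Ne]{Ne} V.~Nekrashevych, Simple groups of dynamical origin, \emph{Ergodic Theory Dynam. Systems} 39 (2019), 707--732.

\bibitem[NN]{NN} B.~H.~Neumann and H.~Neumann, Embedding theorems for groups, \emph{J. London Math. Soc.} 34 (1959), 465--479.

\bibitem[NS]{NS} N.~Nikolov and D.~Segal, Generators and commutators in finite groups; abstract quotients of compact groups, \emph{Invent. Math.} 190 (2012), 513--602.

\bibitem[Re]{Re} B.~R\'emy, Topological simplicity, commensurator super-rigidity and non-linearities of Kac-Moody groups, \emph{Geom. Funct. Anal.} 14 (2004), 810--852.

\bibitem[RZ]{RZ} L.~Ribes and P.~Zalesskii, \emph{Profinite groups}, 2nd ed., Springer, 2010.

\bibitem[Sm]{Sm} S.~Smith, A product for permutation groups and topological groups, \emph{Duke Math. J.} 166 (2017), 2965--2999.

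\bibitem[Wie]{Wie} H.~Wielandt, Eine Verallgemeinerung der invarianten Untergruppen, \emph{Math. Z.} 45 (1939), 209--244.

\bibitem[Wi]{Wi} G.~Willis, Compact open subgroups in simple totally disconnected groups, \emph{J. Algebra} 312 (2007), 405--417.

\end{thebibliography}

\end{document}
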